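# Repeat Multiple-Accumulate Codes Achieve List-Decoding Capacity: Subcode Enumeration and Subspace Labelings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimum distance of repeat multiple-accumulate (RMA) codes approaches the Gilbert–Varshamov bound as accumulators are added. Brehm and Resch asked how well these codes can be list decoded, and whether they are locally similar to random linear codes. We answer both questions for the binary ensemble. With $O(\log^2(B/\varepsilon))$ accumulators, an RMA code inherits every $B$-local property of a random linear code whose rate is larger by $\varepsilon$. In particular, $O(\log^2(1/\gamma))$ accumulators bring the code within $\gamma$ of list-decoding capacity, with list size $O(1/\gamma)$. For $B\ge 1/\varepsilon$, local similarity requires $\Omega(\log(1/\varepsilon))$ accumulators. The proof uses a labeling that resembles the subspace trellis that Rosnes and Ytrehus used to enumerate turbo stopping sets, and combines it with the polynomial Freiman–Ruzsa theorem. Finally, we construct almost $B$-wise uniform linear maps with $O(n\log^2 B)$ gates. These give the same guarantees at every rate, for a code and its dual simultaneously.

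## I. Introduction

An RMA code is the serial concatenation of a repetition code and $m$ accumulators, separated by random interleavers [1], [2]. Encoding takes at most $mn$ additions at length $n$. A few accumulators give linear minimum distance, and the distance tends to the Gilbert–Varshamov (GV) bound as $m$ grows [2]–[4]. This has led to applications in proof systems [5] and quantum coding [6].

Much less is known about sets of several codewords. Brehm and Resch [7, Sec. 1.3] posed the problem of determining the list-decodability of RMA codes. They suggested proving that these codes are *locally similar* to random linear codes, that is, that they avoid the same configurations of a bounded number $B$ of words.

In this work we prove local similarity, with a number of accumulators that is only polylogarithmic in $B$. We work with subcodes, following Rosnes and Ytrehus [8]. To analyze turbo decoding of erasures, they replaced codewords by subcodes, and represented the subcodes by paths in a trellis whose states are *subspaces*. One path stands for many subcodes and is counted once. We likewise attach a subspace to each trellis position of a subcode. If the subcode is an obstruction to local similarity, these subspaces vary slowly over some run of consecutive accumulators. A union bound over labelings, in place of subcodes, shows that they are then nearly constant. Dividing out the common subspace gives a smaller obstruction.

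Mosheiff *et al.* [9] introduced the framework of local properties. They proved local similarity for Gallager codes whose check degree grows linearly with $B$. Guruswami and Mosheiff [10] proved it for random puncturings of codes whose bias is exponentially small in $B$. Applied to sums of randomly chosen bits of a good linear-time encodable code, their theorem gives encoders with $O(n(B+\log(1/\varepsilon)))$ gates, hence $O(n/\gamma)$ gates at gap $\gamma$ to list-decoding capacity. We know of no earlier binary ensemble with these guarantees whose cost per bit is polylogarithmic in $B$ or $1/\gamma$. For $B=1$, linear-size constructions are due to Ishai *et al.* [11] and Druk and Ishai [12]. Linear-time encodable codes that approach the GV bound together with their duals are given in [7].

Two further ideas come from elsewhere. The subspaces are produced by the entropic Freiman–Ruzsa theorem of Gowers, Green, Manners, and Tao [13], which Abbe *et al.* [14] have applied to Reed–Muller codes. Our bound on labelings is a metric Poincaré inequality. Compressing a labeling to a sparse set of vertices before a union bound is in the spirit of the work of Altschuler *et al.* [15] on random regular graphs.

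Section II fixes notation and reduces local similarity to an entropy bound. Section III enumerates subcodes, and Section IV develops subspace labelings. The results on RMA codes are proved in Section V. Section VI treats arbitrary rates and dual codes, and Section VII concludes.

## II. Preliminaries

Logarithms are to base 2, and $H_2$ is the binary entropy function. All parameters other than the length are fixed as $n\to\infty$. The terms $o(1)$ and $\mathrm{poly}(n)$ depend only on these parameters and on $n$. "With high probability" means with probability $1-o(1)$.

### A. RMA Codes

Let $r\ge2$, $n=rk$, and $R=1/r$. Let $\pi_1,\dots,\pi_m$ be independent uniform permutations of $[n]=\{1,\dots,n\}$. A message $u$ of length $k$ is repeated $r$ times to give $y^0$. For $t=1,\dots,m$, put
$$y^t_0=0,\qquad y^t_i=y^t_{i-1}+y^{t-1}_{\pi_t(i)}\quad(i\in[n]).$$
The codeword is $y^m=(y^m_1,\dots,y^m_n)$. The resulting binary code of rate $R$ is denoted by $\mathrm{RA}^m$.

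### B. Definitions and Notation

Let $V=\mathbb F_2^b$. We identify a word $x\in V^n$ with an $n\times b$ binary matrix. Its *type* is the law of $x_i$ for uniform $i$, and $H(x)$ is the entropy of this law. The set $T(x)$ of all rearrangements of $x$ satisfies
$$2^{nH(x)}/\mathrm{poly}(n)\le |T(x)|\le 2^{nH(x)}.\tag{1}$$

The encoder acts on messages $u\in V^k$ column by column. Thus a message of rank $b$ describes a basis of a $b$-dimensional subcode. For a subspace $W\subseteq V$, reduction modulo $W$ commutes with encoding and gives a message of rank $b-\dim W$.

**Definition 1.** A linear code is *$(B,\kappa)$-spread* if $H(x)\ge\kappa b$ whenever the columns of $x$ are $b\le B$ linearly independent codewords.

**Definition 2.** A *$B$-local property* is specified by a family of forbidden subsets of $\mathbb F_2^n$, each of size at most $B$, that is invariant under coordinate permutations. A code has the property if it contains no forbidden set.

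**Example 1.** A code is *$(p,L)$-list-decodable* if every Hamming ball of radius $pn$ contains at most $L$ codewords. This property is $(\lfloor L\rfloor+1)$-local. A lower bound on the $B$th generalized Hamming weight is $B$-local.

### C. Three Known Results

**Fact 1** ([4]; see also [3]). For every $r\ge2$ there is $\delta>0$ such that, with high probability, $\mathrm{RA}^3$ has minimum distance at least $\delta n$.

**Fact 2** ([13, Thm. 1.8], with both variables equal). Let $X,\tilde X$ be independent and identically distributed in $\mathbb F_2^b$. There is a subspace $W$ such that
$$\dim W-H(X)+2H(X\bmod W)\le 11\,\big(H(X+\tilde X)-H(X)\big).$$
The left side is twice the entropic Ruzsa distance from $X$ to the uniform law on $W$.

**Fact 3** ([16]). Let $0<p<1/2$ and $0<\gamma<1-H_2(p)$. With high probability, a random binary linear code of rate $1-H_2(p)-\gamma$ is $(p,H_2(p)/\gamma+2)$-list-decodable.

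We take a random linear code to be the kernel of a uniform parity-check matrix. This differs from the generator-matrix model by $o(1)$ in total variation.

### D. Spread Codes and Local Properties

The next lemma is a form of the threshold characterization in [9]. We include its proof.

**Lemma 1.** Let $0<\varepsilon<\kappa$, and let $n$ be large. If a random linear code of rate $1-\kappa+\varepsilon$ has a given $B$-local property with probability at least $1/2$, then every $(B,\kappa)$-spread code has it.

*Proof.* Suppose that a spread code contains a forbidden set. Let $x$ be a basis matrix of its span, of rank $b$. We may assume $b\ge1$, since otherwise every linear code contains the set. The random code has $s=\lfloor(\kappa-\varepsilon)n\rfloor$ checks. Let $N$ count the members of $T(x)$ whose columns lie in it.

Each member is counted with probability $2^{-sb}$. Two members whose column spaces meet in dimension $j$ are both counted with probability $2^{-s(2b-j)}$. For such a pair $x',x''$ with $j\ge1$, there are $b\times j$ matrices $A',A''$ of rank $j$ with $x'A'=x''A''$.

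If $x''$ is uniform in $T(x)$, then $x''A''$ is uniform in $T(xA'')$. By (1) and spreadness, these pairs therefore form a fraction at most $\mathrm{poly}(n)2^{-\kappa nj}$ of all pairs. Hence
$$\frac{\operatorname{Var}N}{(\mathbb EN)^2}\le\mathrm{poly}(n)\sum_{j=1}^b2^{(s-\kappa n)j}=o(1).$$
The random code thus contains a forbidden set with high probability, a contradiction. ∎

## III. Subcode Enumeration

### A. Trellis Statistics

Fix a message $u\in V^k$. On such messages, each accumulator is a trellis with state space $V$. For uniform $i\in[n]$, define
$$X_t=y^t_i,\qquad X_t'=y^t_{i-1},\qquad A_t=X_t+X_t'=y^{t-1}_{\pi_t(i)},$$
and put
$$h_t=H(y^t),\qquad I_t=I(X_t;X_t'),\qquad J_t=I(A_t;X'_t),\qquad S_t=\sum_{s=1}^t(I_s+J_s).$$
The input $A_t$ has the law of $X_{t-1}$, and $H(X_t\mid X_t')=H(A_t\mid X_t')$. Therefore
$$h_t=h_{t-1}+I_t-J_t.\tag{2}$$
The laws of $X_t$ and $X_t'$ differ by at most $1/n$ in total variation. Also, any two of $X_t,X_t',A_t$ determine the third. It follows that
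$$I(A_t;X_t)=J_t+o(1).\tag{3}$$

### B. The Uniform Interleaver

**Lemma 2.** With high probability, every message $u\in(\mathbb F_2^b)^k$ with $b\le B$ satisfies
$$\sum_{t=1}^mJ_t\le Rh_0+n^{-1/2}.$$

*Proof.* Prescribe the type of $u$ and the laws of all pairs $(X'_t,X_t)$. There are polynomially many choices, and at most $2^{Rnh_0}$ messages have the prescribed type.

Consider the Markov chain started at $0$ whose transition law is that of $X_t$ given $X_t'$. It gives probability exactly $2^{-nH(X_t\mid X_t')}$ to each trellis path with the prescribed pair law. Hence there are at most $2^{n(h_{t-1}-J_t)}$ such paths.

Given the earlier interleavers, the input of accumulator $t$ is uniform in $T(y^{t-1})$. By (1), it produces one of these paths with probability at most $\mathrm{poly}(n)2^{-nJ_t}$. The expected number of messages with the prescribed statistics is thus at most
$$\mathrm{poly}(n)\,2^{n(Rh_0-\sum_tJ_t)}.$$
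The sum over all choices that violate the claim is at most $\mathrm{poly}(n)2^{-\sqrt n}$. ∎

**Lemma 3.** Assume the conclusion of Lemma 2. For every such message, every $t\le m$, and every subspace $W\subseteq V$,
$$S_t\le h_t+o(1),\tag{4}$$
$$h_m-H(X_m\bmod W)\ge(1-R)h_t+RS_t-H(X_t\bmod W)-o(1).\tag{5}$$

*Proof.* By Lemma 2, identity (2), and $R\le1/2$,
$$\begin{aligned}
h_t-\sum_{s>t}J_s&\ge h_t-Rh_0+\sum_{s\le t}J_s-o(1)\\
&=(1-R)h_t+R\sum_{s\le t}I_s+(1-R)\sum_{s\le t}J_s-o(1)\\
&\ge(1-R)h_t+RS_t-o(1).
\end{aligned}\tag{6}$$
This gives (4). Let bars denote the statistics of the message $u\bmod W$. Data processing gives $\bar I_s\le I_s$, and $\bar J_s\ge0$. Applying (2) to both messages, we obtain
$$h_m-\bar h_m\ge h_t-\bar h_t-\sum_{s>t}J_s.$$
Now (5) follows from (6). ∎

## IV. Subspace Labelings

Inequality (5) is useful when $X_t$ is well described by a single subspace. In this section we find such a subspace. We use the subspace metric
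$$d(W,W')=\dim W+\dim W'-2\dim(W\cap W').$$

### A. Subspaces for One Trellis Section

**Definition 3.** Let $X\in V$ and a subspace $W\subseteq V$ be jointly distributed. The *cost* of $W$ for $X$ is
$$c(X,W)=\mathbb E\dim W+H(X)-2H(X\mid X+W).$$
Here $X+W$ is a random affine subspace, which in particular determines $W$.

For constant $W$, the cost is the left side of Fact 2. In general, $H(X\mid X+W)$ is at most both $H(X)$ and $\mathbb E\dim W$. Hence
$$\mathbb E\dim W-H(X)\le c(X,W),\qquad I(X;X+W)\le c(X,W).\tag{7}$$

**Example 2.** Let $V=W_0\oplus W_1$ with both summands of dimension $b/2$, and let $\lambda$ be a uniform bit. Given $\lambda$, draw $X$ and $Y$ independently and uniformly from $W_\lambda$. Any two of $X,Y,X+Y$ have mutual information at most $1$, and $c(X,W_\lambda)\le1$. Yet every constant subspace has cost at least $b/2-1$. Thus the statistics of one accumulator can force only a subspace that varies with the position.

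**Lemma 4.**

1. If $W$ and $W'$ are conditionally independent given $X$, then $\mathbb E\,d(W,W')\le c(X,W)+c(X,W')$.
2. If $W_0$ is constant, then $\dim W_0-H(X)$ and $H(X\bmod W_0)$ are both at most $c(X,W)+\mathbb E\,d(W,W_0)$.

*Proof.* Put $\mathcal A=X+W$ and $\mathcal A'=X+W'$. Conditional independence gives $I(X;\mathcal A,\mathcal A')\le I(X;\mathcal A)+I(X;\mathcal A')$. Since $X$ lies in $\mathcal A\cap\mathcal A'$, which is a coset of $W\cap W'$,
$$\mathbb E\dim(W\cap W')\ge H(X\mid\mathcal A,\mathcal A')\ge H(X\mid\mathcal A)+H(X\mid\mathcal A')-H(X).$$
This proves the first claim.

For the second, note that $\dim W_0\le\dim W+d(W,W_0)$. Moreover, $\mathcal A$ meets at most $2^{d(W,W_0)}$ cosets of $W_0$, so
$$H(X\bmod W_0)\le I(X;\mathcal A)+\mathbb E\,d(W,W_0).$$
Both bounds now follow from (7). ∎

**Lemma 5.** Let $X,Y\in V$ be jointly distributed, let $Z=X+Y$, and put $\eta=I(X;Y)+I(X;Z)+I(Y;Z)$. There is a subspace $W$, depending only on $Z$, with $c(X,W)\le12\eta$ and $c(Y,W)\le12\eta$.

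*Proof.* We first repeat the entropic Balog–Szemerédi–Gowers argument of [13, App. A]. Let $(X_1,Y_1)$ and $(X_2,Y_2)$ be copies of $(X,Y)$ that are conditionally independent given $Z$. Put $U=X_1+Y_2=X_2+Y_1$. By submodularity,
$$H(U)+H(U,X_1,Y_1)\le H(U,X_1)+H(U,Y_1)\le2H(X)+2H(Y).$$
We have $H(U,X_1,Y_1)=2H(X,Y)-H(Z)$ and $H(X\mid Z)=H(X,Y)-H(Z)$. Also, $H(X_1+X_2\mid Z)=H(U\mid Z)\le H(U)$. Therefore
$$H(X_1+X_2\mid Z)-H(X\mid Z)\le2\big(H(X)+H(Y)+H(Z)\big)-3H(X,Y)=\eta.$$

Apply Fact 2 to the law of $X$ given $Z=z$ to obtain $W_z$, and set $W=W_Z$. Averaging over $z$ gives
$$\mathbb E\dim W+H(X\mid Z)-2H(X\mid Z,X+W)\le11\eta.$$
Since conditioning does not increase entropy, $c(X,W)\le11\eta+I(X;Z)\le12\eta$. Given $Z$, the variable $Y$ is a translate of $X$, so the same $W$ works for $Y$. ∎

### B. Labelings Across the Interleavers

Form a graph with nodes $(t,i)$, where $0\le t\le m$ and $i\in[n]$. Positions in this graph are read modulo $n$. Join $(t,i)$ to its two *children*, $(t-1,\pi_t(i))$ and $(t-1,\pi_t(i+1))$. These are the inputs immediately before and after that trellis state.

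**Definition 4.** A *subspace labeling* $\omega$ assigns a subspace of $\mathbb F_2^B$ to each node. Its *variation* $e_t(\omega)$ is the average distance between the labels at the two ends of an edge joining layers $t$ and $t-1$. Its *dispersion* in layer $t$ is
$$\mu_t(\omega)=\frac1{n^2}\sum_{i,j}d\big(\omega(t,i),\omega(t,j)\big).$$

There are at most $2^{B^2}$ labels, and all distances are at most $B$.

**Lemma 6.** Let $0<\theta<1$, $\rho=\theta^2/(256B^4)$, and $\ell=\lceil2\log(1/\rho)\rceil$. With high probability, every subspace labeling satisfies
$$\mu_t(\omega)\le4\sum_{s=t-\ell+1}^{t+1}e_s(\omega)+\theta\qquad\text{for all }\ell\le t<m.$$

*Proof.* It suffices to treat one value of $t$.

*Step 1 (Descendants).* Each node of layer $t$ has $2^\ell$ descendants in layer $t-\ell$, counted with multiplicity. A bounded set of positions, after uniform interleaving, contains two adjacent positions with probability $O(1/n)$. Distinct nonadjacent nodes have distinct children. By induction over the layers and Markov's inequality, with high probability all but $o(n)$ nodes of layer $t$ have distinct descendants.

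A uniform descending path from a uniform node uses a uniform edge at each step. Hence the average distance between the labels of a node and of its descendants is at most
$$e=\sum_{s=t-\ell+1}^te_s(\omega).$$

*Step 2 (Compression).* Make the following auxiliary random choices, independently of $\pi_{t+1}$. Mark each node of layer $t-\ell$ independently with probability $\rho$. If $(t,i)$ has distinct descendants and at least one is marked, let $g(i)$ be a uniformly chosen marked descendant. Otherwise leave $g(i)$ undefined.

For a labeling $\omega$, put $\tilde\omega(i)=\omega(g(i))$, with $\tilde\omega(i)=\{0\}$ if $g(i)$ is undefined. Let
$$D=\frac1n\sum_id\big(\omega(t,i),\tilde\omega(i)\big).$$
Conditioned on being defined, $g(i)$ is a uniform descendant, by symmetry. Also, $(1-\rho)^{2^\ell}\le\exp(-1/\rho)\le\rho$. Thus, for every $\omega$,
$$\mathbb E_{\rm aux}D\le e+B\rho+o(1).\tag{8}$$
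With high probability there are at most $2\rho n$ marks. In that case, as $\omega$ ranges over all labelings, $\tilde\omega$ takes at most $2^{2\rho B^2n}=2^{\theta^2n/(128B^2)}$ values.

*Step 3 (The next interleaver).* For a labeling $f$ of layer $t$, put
$$\Phi(f)=\frac1n\sum_id\big(f(\pi_{t+1}(i)),f(\pi_{t+1}(i+1))\big).$$
For fixed $f$, the mean of $\Phi(f)$ is at least $\mu_t(f)$. A transposition in $\pi_{t+1}$ changes $\Phi(f)$ by at most $4B/n$. Azuma's inequality, applied while $\pi_{t+1}$ is revealed one value at a time, gives
$$\Pr\big[\Phi(f)<\mu_t(f)-\theta/2\big]\le\exp\big(-\theta^2n/(128B^2)\big).$$
By the count in Step 2, with high probability
$$\mu_t(\tilde\omega)\le\Phi(\tilde\omega)+\theta/2\quad\text{for all }\omega.\tag{9}$$
By Markov's inequality, the interleavers are with high probability such that (9) fails with auxiliary probability $o(1)$. Fix interleavers with this property and that of Step 1.

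*Step 4 (Conclusion).* The nodes $(t,\pi_{t+1}(i))$ and $(t,\pi_{t+1}(i+1))$ are the children of $(t+1,i)$. Hence $\Phi(\omega(t,\cdot))\le2e_{t+1}(\omega)$. Replacing $\omega(t,\cdot)$ by $\tilde\omega$ changes each of $\mu_t$ and $\Phi$ by at most $2D$. Whenever (9) holds, we therefore have
$$\mu_t(\omega)\le2e_{t+1}(\omega)+4D+\theta/2.$$
Average over the auxiliary choices, using $\mu_t\le B$ when (9) fails. The claim follows from (8) and $4B\rho\le\theta/64$. ∎

### C. A Common Subspace

**Lemma 7.** Assume the conclusion of Lemma 6, and let $n$ be large. For every message $u\in(\mathbb F_2^b)^k$ with $b\le B$, and every $t$ with $\ell<t<m$, there is a constant subspace $W\subseteq\mathbb F_2^b$ such that
$$H(X_t\bmod W)\le\Delta_t,\qquad\dim W\le h_t+\Delta_t,$$
where $\Delta_t=408(S_{t+1}-S_{t-\ell-1})+2\theta$.

*Proof.* Put $c_s=24(I_s+J_s)$. By (3) and two applications of Lemma 5, there are subspaces $P_s$ and $Q_s$, both functions of the uniform position $i$, such that each of
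$$c(X_s,P_s),\quad c(A_s,P_s),\quad c(X'_s,Q_s),\quad c(A_s,Q_s)$$
is at most $c_s+o(1)$.

Regard $\mathbb F_2^b$ as a subspace of $\mathbb F_2^B$. Label the nodes independently, drawing $\omega(s,j)$ from the law of $P_s$ given $X_s=y^s_j$. Layer $0$ plays no role. For uniform $j$, the pair $(y^s_j,\omega(s,j))$ has the law of $(X_s,P_s)$. Moreover, given $y^s_j$, the label is independent of every function of $j$.

For $s\ge2$, the first part of Lemma 4 now gives
$$\begin{aligned}
\mathbb E\,d\big(\omega(s-1,\pi_s(i)),P_s\big)&\le c_{s-1}+c_s+o(1),\\
\mathbb E\,d\big(\omega(s,i),P_s\big)&\le2c_s+o(1).
\end{aligned}$$
The same bounds hold with $Q_s$ in place of $P_s$ and $\omega(s,i-1)$ in place of $\omega(s,i)$. Here the cyclic convention changes $X_s'$ only when $i=1$. This changes the cost by $o(1)$, because the cost is a uniformly continuous function of a law on a fixed finite set.

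By the triangle inequality, $\mathbb E\,e_s(\omega)\le c_{s-1}+3c_s+o(1)$. Lemma 6 applies to every realization of $\omega$, so
$$\mathbb E\,\mu_t(\omega)\le16\sum_{s=t-\ell}^{t+1}c_s+\theta+o(1).$$
Up to $B/n$, the left side is the mean distance between two independent copies of $P_t$. Some constant $W$ therefore satisfies the same bound on $\mathbb E\,d(P_t,W)$. The second part of Lemma 4 completes the proof, since $17\cdot24=408$. ∎

## V. List-Decodability of RMA Codes

### A. Local Similarity

**Theorem 1.** For every $r\ge2$ there is a constant $K_r$ with the following property. Let $R=1/r$, $B\ge1$, and $0<\varepsilon\le R/2$, and fix
$$m\ge K_r\log^2(B/\varepsilon).$$
With high probability, $\mathrm{RA}^m$ is $(B,1-R-\varepsilon)$-spread. It then has every $B$-local property that a random linear code of rate $R+2\varepsilon$ has with probability at least $1/2$.

*Proof.* The last statement follows from the first by Lemma 1. Take $\delta$ from Fact 1, and put
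$$\alpha=H_2(\delta/3),\qquad\theta=\varepsilon\alpha/10,\qquad\kappa=1-R-\varepsilon.$$
The integer $\ell$ of Lemma 6 satisfies $16\le\ell=O_r(\log(B/\varepsilon))$. Fix interleavers for which Fact 1 and Lemmas 2 and 6 hold.

Suppose that the code is not $(B,\kappa)$-spread. Choose a message $u\in(\mathbb F_2^b)^k$ of rank $b$ with $h_m<\kappa b$, where $b\ge1$ is as small as possible. By minimality, $H(X_m\bmod W)\ge\kappa(b-\dim W)$ for every nonzero subspace $W$. Thus
$$h_m-H(X_m\bmod W)<\kappa\dim W\qquad(W\ne\{0\}).\tag{10}$$

Let $\ell<t<m$, and take $W$ from Lemma 7. We claim that
$$\varepsilon h_t+RS_t\le2\Delta_t+o(1).\tag{11}$$
If $W=\{0\}$, then $h_t\le\Delta_t$, and (11) follows from (4). Otherwise, (5) and (10) give
$$(1-R)h_t+RS_t-\Delta_t-o(1)\le\kappa(h_t+\Delta_t),$$
which again implies (11).

A column of $y^3$ has weight at least $\delta n$. The corresponding column of $y^4$, preceded by the initial state, therefore changes value at least $\delta n$ times. For large $n$ it takes each binary value at least $\delta n/3$ times, so $h_4\ge\alpha$. By (2), $h_t\ge\alpha-S_t$.

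Substitute this into (11). Since $\varepsilon\le R/2$ and $S_t$ is nondecreasing in $t$, for large $n$ we obtain
$$816\,(S_{t+1}-S_{t-\ell-1})\ge\frac{\varepsilon\alpha}{2}+\frac R2S_{t-\ell-1}.$$
Put $z_j=S_{j(\ell+2)}+\varepsilon\alpha/R$. Taking $t+1=j(\ell+2)$ gives
$$z_j\ge\Big(1+\frac R{1632}\Big)z_{j-1}\qquad\text{for }1\le j\le\frac m{\ell+2}.$$
However, $z_0=\varepsilon\alpha/R$, and $z_j\le B+1$ by (4). Hence $\lfloor m/(\ell+2)\rfloor=O_r(\log(B/\varepsilon))$. This contradicts the choice of $m$ when $K_r$ is large enough. ∎

**Theorem 2.** Let $R=1/r$, $0<p<1/2$, and $\gamma=1-H_2(p)-R>0$. There is $m_0=O_r(\log^2(2/\gamma))$ such that, for every fixed $m\ge m_0$, the code $\mathrm{RA}^m$ is with high probability $(p,H_2(p)/\gamma+3)$-list-decodable.

*Proof.* Take $\varepsilon=\gamma^2/(2r)$ and $B=\lfloor H_2(p)/\gamma\rfloor+4$. By Fact 3, a random linear code of rate $R+2\varepsilon$ has, with high probability, list size at most
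$$\frac{H_2(p)}{\gamma-\gamma^2/2}+2\le\frac{H_2(p)}\gamma+3.$$
Apply Theorem 1. ∎

### B. A Lower Bound

**Lemma 8.** Let $B\ge1/\varepsilon$. If, for arbitrarily large $n$, some choice of interleavers makes $\mathrm{RA}^m$ $(B,1-R-\varepsilon)$-spread, then $m\ge\log(R/\varepsilon)-2$.

*Proof.* Each bit of $y^0$ is a sum of at most $2^m$ codeword bits. The repetition constraints therefore give $n-k$ independent checks of weight at most $2^{m+1}$.

Choose $j=\lfloor k/2^{m+1}\rfloor$ of them. For large $n$, their supports lie in a set $Z$ of $k+j-B$ positions. The projection of the code onto $Z$ has dimension at most $k-B$, so some $B$-dimensional subcode vanishes on $Z$. A basis matrix $x$ of this subcode satisfies
$$H(x)\le1+B(1-|Z|/n)=1+B\big(1-R-R2^{-m-1}\big)+o(1).$$
Spreadness forces $R2^{-m-1}\le\varepsilon+1/B\le2\varepsilon$. ∎

### C. Remarks

Theorem 2 bounds the list size. It does not provide an efficient list decoder, and the interleavers are random. The numerical constants have not been optimized.

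## VI. Arbitrary Rates and Dual Codes

We now place a random map between an encoder and a transposed encoder, as in [11], [12]. Here the random map is a single interleaver.

**Construction 1.** Apply Theorem 1 with $r=8$ and $\varepsilon=1/16$. Fix a $(B,3/4)$-spread RMA code of dimension $n$ and length $N=8n$, with $m=O(\log^2(2B))$. Let $G$ be its $N\times n$ generator matrix. For a uniform $N\times N$ permutation matrix $\Pi$, put
$$M=G^{\mathsf T}\Pi G.$$

The transpose of an accumulator is an accumulator run backwards. Thus $M$ and $M^{\mathsf T}$ are each computed by $O(n\log^2(2B))$ two-input XOR gates, with an absolute implied constant. They also have the same law.

**Theorem 3.** For every $b\le B$ and all $n\times b$ binary matrices $U,Y$ with $U$ of rank $b$,
$$\big|\,2^{nb}\Pr[MU=Y]-1\,\big|\le\mathrm{poly}(n)\,2^{-n}.$$

*Proof.* Let $\langle\cdot,\cdot\rangle$ be the entrywise inner product. Fourier inversion gives
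$$2^{nb}\Pr[MU=Y]=\sum_{Z\in\mathbb F_2^{n\times b}}(-1)^{\langle Z,Y\rangle}\,\mathbb E(-1)^{\langle GZ,\Pi GU\rangle}.$$
The term $Z=0$ equals $1$. If $Z$ has rank $j\ge1$, write $Z=Z'A$, where $Z'$ is $n\times j$ and $A$ is $j\times b$. Put $w=GZ'$ and $x=GUA^{\mathsf T}$. The columns of each of these matrices are $j$ independent codewords.

The expectation above equals $F(w)$, where $F(v)=\mathbb E(-1)^{\langle v,\Pi x\rangle}$. The function $F$ is constant on $T(w)$, and Parseval's identity gives $\sum_vF(v)^2=2^{Nj}/|T(x)|$. By (1) and spreadness,
$$F(w)^2\le\frac{2^{Nj}}{|T(x)|\,|T(w)|}\le\mathrm{poly}(n)\,2^{-Nj/2}.$$
Thus $|F(w)|\le\mathrm{poly}(n)2^{-2nj}$. At most $2^{(n+b)j}$ matrices $Z$ have rank $j$. Summing over $j$ proves the claim. ∎

**Theorem 4.** For every $R\in(0,1)$ and $B\ge1$, there is an ensemble of binary linear codes $C$ of dimension $k=\lfloor Rn\rfloor$ with the following properties.

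1. Both $C$ and $C^\perp$ have encoders with $O(n\log^2(2B))$ XOR gates, with an absolute implied constant.
2. For every fixed $\varepsilon>0$, with high probability $C$ is $(B,1-R-\varepsilon)$-spread and $C^\perp$ is $(B,R-\varepsilon)$-spread.

In particular, at any rate $1-H_2(p)-\gamma>0$, list size $H_2(p)/\gamma+3$ is achieved with $O(n\log^2(2/\gamma))$ gates.

*Proof.* Let $M_0$ be the upper left $(n-k)\times k$ block of $M$. Put $C=\{(u,M_0u)\}$, so that $C^\perp=\{(M_0^{\mathsf T}v,v)\}$. The first property follows from Construction 1.

Let $x$ be an $n\times b$ matrix of rank $b\le B$. Its columns can lie in $C$ only if its first $k$ rows have rank $b$. By Theorem 3, they do so with probability at most $(1+o(1))2^{-(n-k)b}$. By (1), at most $\mathrm{poly}(n)2^{(1-R-\varepsilon)nb}$ matrices satisfy $H(x)<(1-R-\varepsilon)b$. A union bound proves the second property for $C$. The argument for $C^\perp$ is identical.

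The last statement follows from Lemma 1 and Fact 3, as in Theorem 2. ∎

## VII. Conclusion and Future Work

We have shown that binary RMA codes are locally similar to random linear codes and achieve list-decoding capacity, which answers the question of Brehm and Resch. Passing from subcodes to subspace labelings keeps the number of accumulators polylogarithmic in the list size and in the inverse gap. One further interleaver and a transposed encoder extend the result to all rates and to dual codes.

For $B=\lceil1/\varepsilon\rceil$, the number of accumulators needed for local similarity lies between $\Omega(\log(1/\varepsilon))$ and $O(\log^2(1/\varepsilon))$. We have not determined its exact order. One logarithmic factor comes from the window length in Lemma 6, whose proof uses only the size and the diameter of the label space. Larger alphabets and efficient list decoding are also left open.
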